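\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\rk}{\mathrm k}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\od}{\,\mathrm d}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
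\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Multiplicity one for hyperspherical spaces]{Multiplicity one for polarized strongly tempered hyperspherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rk$ be a $p$-adic field. We determine which polarized hyperspherical Hamiltonian spaces with trivial generic stabilizer have the multiplicity-one property over all finite extensions of $\rk$: they are those whose moment map has connected generic fibers. For these spaces, local periods are unique for all irreducible representations, and even for all standard modules. The proof involves no case analysis and applies to all $\rk$-forms. It rests on an integrated version of the vector-valued Gelfand--Kazhdan criterion, in which only generic orbits have to be examined.
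\end{abstract}

\maketitle

\section{Introduction and main results}

Uniqueness of local periods is what makes a global period Eulerian, and it is the usual source of local functional equations.

Let $\rk$ be a non-archimedean local field of characteristic zero, and let $G$ be a connected reductive group over $\rk$. All representations of $p$-adic groups are complex and smooth. Given a $\rk$-subgroup $H\subset G$, a representation $\omega$ of $H(\rk)$ and a representation $\pi$ of $G(\rk)$, we write
\[
\mathrm B_H(\pi\times\omega,\C)
\]
for the space of $H(\rk)$-invariant bilinear forms on $\pi\times \omega$. As in \cite{CSW}, $(G,\omega)$ is called a Gelfand pair if this space has dimension at most one whenever $\pi$ is irreducible.

Chen, Sun and Weng \cite{CSW} raise the problem of deciding which of the pairs attached to the hyperspherical Hamiltonian spaces of \cite{BZSV} are Gelfand pairs. The strongly tempered spaces are of special interest, since they account for the Gan--Gross--Prasad periods and for many Rankin--Selberg integrals \cite{WZ,MWZ}. So far they have been treated one family at a time. See \cite{AGRS,Wa2,GGP} for Bessel periods, \cite{CSW} for Asai Rankin--Selberg periods, and the recent papers \cite{Ge1,Ge2,GMZ} for models in the list of Wan and Zhang. For standard modules, uniqueness is known in fewer cases, among them those of \cite{MW,Ch}.

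The proofs for irreducible representations rely on the Gelfand--Kazhdan criterion \cite{GK} or on its vector-valued form \cite{CSW}. Two things keep them from being uniform. One must control the invariant distributions supported on every singular orbit. One also needs an automorphism of $G(\rk)$ that carries each irreducible representation to its contragredient, and this is not always available. Both difficulties are visible in the treatment of $E_7$ in \cite{Ge1}. We prove a criterion that avoids them (Theorem \ref{thm:crit}), and use it to solve the problem for all polarized spaces with trivial generic stabilizer (Theorem \ref{thm:main}, our main result).

Some notation is needed. A \emph{standard module} is a normalized induced representation $\Ind_{P(\rk)}^{G(\rk)}(\tau\otimes\nu)$, where $P$ is a parabolic $\rk$-subgroup with Levi quotient $M$, $\tau$ is an irreducible tempered representation of $M(\rk)$, and $\nu$ is a positive unramified character in the closed positive chamber. Every irreducible representation is a quotient of a standard module. Let $\Xi$ denote Harish-Chandra's spherical function on $G(\rk)$.

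\begin{thm}\label{thm:crit}
Suppose that $G$ is a closed subgroup of a linear algebraic $\rk$-group $\mathbf G$. Let $\Omega$ be an admissible representation of $\mathbf G(\rk)$ with an invariant inner product, such that
\begin{equation}\label{eq:int}
\int_{G(\rk)}|\la \phi,g\phi'\ra|\,\Xi(g)\od g<\infty\qquad(\phi,\phi'\in\Omega).
\end{equation}
\begin{enumerate}
\item The supremum of $\dim \mathrm B_G(\pi\times\Omega,\C)$ over all standard modules $\pi$ equals its supremum over the irreducible tempered representations.
\item Let $c$ be a $\rk$-automorphism of $G$ with $c^2=1$, and let $J:\Omega\to\Omega$ be a conjugate-linear bijection with $Jg=c(g)J$ for $g\in G(\rk)$. Suppose that the absolutely convergent integral
\begin{equation}\label{eq:sym}
\int_{G(\rk)}\la\phi_1,g\phi_3\ra\,\la\phi_2,c(g)\phi_4\ra\od g\qquad(\phi_i\in\Omega)
\end{equation}
is symmetric in $\phi_3$ and $\phi_4$. Then $\dim \mathrm B_G(\pi\times\Omega,\C)\le1$ for every standard module $\pi$.
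\end{enumerate}
\end{thm}

The group $\mathbf G$ is auxiliary and need not be reductive. The restriction of $\Omega$ to $G(\rk)$ is not assumed to be admissible.

We now describe the pairs to which this applies, following \cite[Section 3]{BZSV}. A \emph{polarized datum} consists of the following objects, all defined over $\rk$.
\begin{itemize}
\item An $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g=\operatorname{Lie}G$, possibly zero. It defines a grading $\g=\bigoplus\g_i$ and a parabolic subgroup $Q=LU$ with $\fl=\g_0$ and $\mathfrak u=\g_{>0}$. The space $\g_1$ has the symplectic form $\kappa(f,[\cdot,\cdot])$, where $\kappa$ is the Killing form.
\item A connected reductive subgroup $H_0\subset G$ centralizing the triple, and a symplectic representation $S$ of $H_0$.
\item A decomposition of $W:=S\oplus\g_1$ into $H_0$-stable Lagrangians, $W=V\oplus V^*$.
\end{itemize}
Put $H=H_0\ltimes U$. The map $u\mapsto((\log u)_1,\kappa(f,\log u))$ is a homomorphism from $U$ to the Heisenberg group $\Heis(W)=W\times\Ga$. Fix a nontrivial character $\psi$ of $\rk$. Let $\omega$ be the representation of $H(\rk)$ on $\mathrm C_c^\infty(V(\rk))$ in which $U(\rk)$ acts through the Schr\"odinger representation with central character $\psi$, and $H_0(\rk)$ acts by unitarily normalized linear substitutions. Put
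\[
X=G\times^H (W/V^*)=G\times^HV,\qquad \Psi=G\times^H(\Heis(W)/V^*).
\]
Then $\Psi\to X$ is an equivariant $\Ga$-torsor. The Hamiltonian space of the datum is the corresponding twisted cotangent bundle $\cM$ of $X$, with moment map $\mu:\cM\to\g^*$.

We call the datum \emph{free} if a Borel subgroup of $G_{\bar\rk}$ has a dense orbit in $X$ with trivial stabilizer. Equivalently, $\cM$ is coisotropic and has trivial generic stabilizer (Remark \ref{rem:free}).

\begin{thm}\label{thm:main}
For a free polarized datum over $\rk$, the following are equivalent.
\begin{enumerate}
\item[(a)] The generic fibers of $\mu$ are geometrically connected.
\item[(b)] Over every finite extension of $\rk$, including $\rk$ itself, and for every standard module $\pi$,
\[
\dim\mathrm B_H(\pi\times\omega,\C)\le1.
\]
\item[(c)] Over every finite extension of $\rk$, $(G,\omega)$ is a Gelfand pair.
\end{enumerate}
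\end{thm}

There is no restriction on the residue characteristic, and $G$ need not be quasi-split. Condition (a) says that the little Weyl group of $\cM$ is the whole Weyl group of $G$, which is the strongly tempered situation of \cite{WZ,MWZ}. It can be tested one simple root at a time (Lemma \ref{lem:orbits}). After dividing by the central subgroup that acts trivially, the theorem applies to Whittaker models, to Bessel models, and to the ten models of \cite{WZ}. In particular it gives a new proof of the multiplicity-one theorem for $(\GL_{n+1},\GL_n)$.

Here are some cases in which $\omega$ is infinite-dimensional.

\begin{cor}\label{cor:RS}
Consider one of the following data, where $V$ is the standard representation of the first general linear factor of $H_0$.
\begin{enumerate}
\item $G=\operatorname{Res}_{E/\rk}\GL_n$ for a quadratic \'etale algebra $E$, $e=0$, $H_0=\GL_n$.
\item $G=\GL_{n+m}$ with $m\in\{n-1,n\}$, $e=0$, $H_0=\GL_n\times\GL_m$.
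\item $G=\GL_{2n}$, $e$ of Jordan type $(2^n)$, $H_0=\GL_n$.
\item $G=\mathrm{GSp}_6$, $e$ of Jordan type $(3,3)$, $H_0=\GL_2$.
\item $G=(E_6^{\mathrm{sc}}\times\Gm)/\mu_3$, $e$ of type $D_4$, $H_0=\GL_3$.
\end{enumerate}
Then $\dim\mathrm B_H(\pi\times(\omega\otimes\chi),\C)\le1$ for every character $\chi$ of $H_0(\rk)$ and every $\pi$ that is irreducible or a standard module.
\end{cor}

For irreducible $\pi$ and a field $E$, case (1) is the non-archimedean part of \cite[Theorem 1.4]{CSW}. Cases (2)--(5) are the local periods underlying the integrals of Bump--Friedberg \cite{BF}, Jacquet--Shalika \cite{JS}, Bump--Ginzburg \cite{BG} and Ginzburg \cite{Gi}. No value of the complex parameter in $\chi$ is excluded.

\begin{rem}
The action of $\SL_2$ on $V=\rk^2$ gives a free datum that violates (a). Freeness cannot simply be dropped. For $\SL_n$ acting on $\rk^n$ with $n\ge3$, the generic nonempty fibers of $\mu$ are connected, but the trivial representation has two independent periods. We prove nothing here over archimedean fields, and Theorem \ref{thm:main} does not cover data for which $W$ has no $H_0$-stable polarization over $\rk$.
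\end{rem}

\begin{rem}
Several ingredients have well-known ancestors. Lemma \ref{lem:euler} is a variant of the support projection formula of Meyer and Solleveld \cite{MS}; see also \cite{SS,BKV}. That tempered periods are integrals of matrix coefficients is a theme of \cite{SV,BP}, and \cite{BP} regularizes unipotent integrals by averaging along a cocharacter, as we do in Lemma \ref{lem:lift}. The analysis of Borel orbits by simple roots follows Knop \cite{Kn2}, and the use of Weyl involutions follows Akhiezer and Vinberg \cite{AV}.
\end{rem}

\section{Proof of Theorem \ref{thm:crit}}

We first expand vectors of $\Omega$ along the Bruhat--Tits building. Summing this expansion over a horoball will give part (1), and summing it over the whole building will give part (2).

Let $\|g\|$ be the largest absolute value of a matrix entry of $g$ acting on $\bigwedge^\bullet\g$. For $\varepsilon>0$ and a compact open subgroup $K$, the Cartan decomposition and \cite[Lemme II.1.1]{Wa1} give
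\begin{equation}\label{eq:Xi}
\|g\|^{-1/2}\ll\Xi(g)\ll\|g\|^{-1/2+\varepsilon},\qquad \operatorname{vol}(KgK)\gg\|g\|.
\end{equation}
Hence a $K$-bi-invariant function $F$ with $\int|F|\,\Xi<\infty$ is $O(\Xi)$, and so is square-integrable. In particular \eqref{eq:sym} converges absolutely.

Fix a closed embedding $\mathbf G\subset\SL(R)$ over $\rk$. Let $\cB$ be the extended building of $G(\rk)$, and let $q$ be the order of the residue field. By \cite[Theorem 2.2.1]{La}, there is a $G(\rk)$-equivariant toral map $x\mapsto\|\cdot\|_x$ from $\cB$ to the space of norms on $R$. This means that for each maximal split torus $A\subset G$ and each point $o$ of its apartment, $R$ has a basis of $A$-eigenvectors $r_i$, of weights $\chi_i$, such that
\begin{equation}\label{eq:toral}
\Big\|\sum t_ir_i\Big\|_{o+v}=\max_i|t_i|\,\|r_i\|_o\,q^{-\la\chi_i,v\ra}\qquad(v\in X_*(A)\otimes\R).
\end{equation}
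Fix an integer $r\ge0$. Using operator norms, put
\[
K_x=\{g\in\mathbf G(\rk):\|g-1\|_x<q^{-r}\},\qquad \Omega_r=\sum_{x\in\cB}\Omega^{K_x}.
\]
The groups $K_x$ are compact and open in $\mathbf G(\rk)$. The spaces $\Omega_r$ are $G(\rk)$-stable and exhaust $\Omega$ as $r$ grows.

\begin{lem}\label{lem:geod}
If $y$ lies on the geodesic segment $[o,x]$, then $K_y\subset K_xK_o$.
\end{lem}

\begin{proof}
Choose an apartment containing $o$ and $x$, and use \eqref{eq:toral}. Choose $\lambda\in X_*(A)$ such that each $\la\chi_i-\chi_j,\lambda\ra$ has the same sign as $\la\chi_i-\chi_j,x-o\ra$. As one moves from $o$ to $x$, the norm of the matrix unit $r_j\mapsto r_i$ decreases, is constant, or increases, according as this sign is $+$, $0$ or $-$.

Gaussian elimination writes $g\in K_y$ as $g_+g_0g_-$, where $g_\pm$ are block unipotent and $g_0$ is block diagonal with respect to $\lambda$, and each factor is within distance less than $q^{-r}$ of $1$ for $\|\cdot\|_y$. The factors lie in $\mathbf G(\rk)$, because the open cell of $\GL(R)$ attached to $\lambda$ meets $\mathbf G$ in the open cell of $\mathbf G$ \cite[Proposition 2.1.8]{CGP}. Thus $g_+g_0\in K_x$ and $g_-\in K_o$.
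\end{proof}

A \emph{cell} is a nonempty intersection of a facet of $\cB$ with the inverse image of a facet of the building of $\GL(R)$. By \eqref{eq:toral}, a cell is a relatively open convex polytope in an apartment. It is bounded because $G\subset\SL(R)$. The cells form a locally finite $G(\rk)$-stable partition of $\cB$ with compact open stabilizers, and every parabolic subgroup of $G(\rk)$ has finitely many orbits on them. The group $K_x$ depends only on the cell $\Delta$ containing $x$. Let $E_\Delta$ be the operator of averaging over this group. It is an orthogonal projection of finite rank on $\Omega$, and $E_{g\Delta}=gE_\Delta g^{-1}$.

Write $\eu$ for the Euler characteristic with compact supports.

\begin{lem}\label{lem:euler}
Let $C\subset\cB$ be a compact set that is star-shaped about $o$ and meets the closure of each cell in a convex polytope, possibly empty. Then
\[
\sum_\Delta\eu(\Delta\cap C)\,E_\Delta\phi=\phi\qquad(\phi\in\Omega^{K_o}).
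\]
\end{lem}

\begin{proof}
For $x\in\Delta$, the vector $E_\Delta\phi$ is the average of $g\phi$ over $g\in K_xK_o/K_o$. It therefore depends only on the set $K_xK_o$. Let $\mathcal D$ be the finite collection of the sets $K_xK_o$ with $x\in C$, ordered by inclusion. Its least element is $K_o$. For $D\in\mathcal D$, put $n(D)=\eu\{x\in C:K_xK_o=D\}$.

The polyhedral set $\{x\in C:K_xK_o\subset D\}$ is closed, since the condition $g\in K_x$ is open in $x$. It is star-shaped about $o$ by Lemma \ref{lem:geod}. So it is compact and contractible, and $\sum_{D'\subset D}n(D')=1$ for every $D\in\mathcal D$. By induction, $n(K_o)=1$ and all other $n(D)$ vanish. The lemma follows.
\end{proof}

\begin{lem}\label{lem:expand}
Let $b:\cB\to\R$ be continuous, convex, and affine on each cell. Put $b(\Delta)=\sup_\Delta b$. Let $\ell$ be a linear functional on $\Omega_r$, let $\phi\in\Omega^{K_o}$, and let $t\ge b(o)$. Then
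\[
\ell(\phi)=\sum_{b(\Delta)\le t}(-1)^{\dim\Delta}\ell(E_\Delta\phi),
\]
provided that the series converges absolutely.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:euler} to
\[
C_n=\{x:\ b(x)\le t,\quad q^{-n}\|\cdot\|_o\le\|\cdot\|_x\le q^n\|\cdot\|_o\}.
\]
Its hypotheses follow from \eqref{eq:toral}, since each cell lies in an apartment with $o$. By inclusion and exclusion, $|\eu(\Delta\cap C_n)|$ is at most the number of faces of $\Delta$, which is bounded. For fixed $\Delta$ and large $n$ we have $\Delta\cap C_n=\Delta\cap\{b\le t\}$. This set has Euler characteristic $(-1)^{\dim\Delta}$ if $b(\Delta)\le t$. Otherwise it is empty, or is the disjoint union of two open polytopes of consecutive dimensions, and its Euler characteristic is zero. Now use dominated convergence.
\end{proof}

\noindent\textbf{Proof of part (1).}
Let $P,M,\tau,\nu$ define a standard module. For a $G(\rk)$-stable subspace $\Omega'\subset\Omega$ and an unramified character $\chi$ of $M(\rk)$, let $\Per(\Omega',\chi)$ be the space of bilinear forms $\ell$ on $\Omega'\times\tau$ such that
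\[
\ell(p\phi,\tau(p)v)=\delta_P(p)^{1/2}\chi(p)^{-1}\ell(\phi,v)\qquad(p\in P(\rk)).
\]
Here $\delta_P(p)=|\det \Ad(p)|_{\operatorname{Lie}P}|$. Frobenius reciprocity identifies $\Per(\Omega,\chi)$ with $\mathrm B_G(\Ind(\tau\otimes\chi)\times\Omega,\C)$.

Since $\nu$ is dominant, there is a function $b$ as in Lemma \ref{lem:expand} with
\[
b(px)=b(x)-\log\nu(p)\qquad(p\in P(\rk)).
\]
If $\nu=1$, take $b=0$. Otherwise, take a positive multiple of the Busemann function of the $P(\rk)$-fixed point at infinity determined by $\nu$. It is convex, and it is affine on the apartments containing that point at infinity; every facet lies in one of these.

We claim that if $|\chi|=\nu$ and $\ell\in\Per(\Omega_r,\chi)$, then
\begin{equation}\label{eq:conv}
\sum_\Delta e^{-b(\Delta)}|\ell(E_\Delta\phi,v)|<\infty\qquad(\phi\in\Omega,\ v\in\tau).
\end{equation}
It suffices to sum over the $P(\rk)$-orbit of one cell $\Delta$. Let $(\phi_i)$ be an orthonormal basis of $E_\Delta\Omega$. Then
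\[
\ell(E_{p\Delta}\phi,v)=\delta_P(p)^{1/2}\chi(p)^{-1}\sum_i\la\phi,p\phi_i\ra\,\ell(\phi_i,\tau(p)^{-1}v).
\]
The last factor is a smooth matrix coefficient of $\tau$, hence is $O(\Xi^M(p))$. So the sum over the orbit is bounded by a multiple of
\[
\sum_i\int_{P(\rk)}|\la\phi,p\phi_i\ra|\,\delta_P(p)^{1/2}\,\Xi^M(p)\od_lp,
\]
where $\mathrm d_lp$ is a left Haar measure. Write $G(\rk)=P(\rk)K$ with $K$ a special maximal compact subgroup. The function $pk\mapsto\delta_P(p)^{1/2}\Xi^M(p)$ has left $K$-average $\Xi$. Thus \eqref{eq:conv} follows from \eqref{eq:int}.

Now let $\ell_1,\dots,\ell_m\in\Per(\Omega,\nu)$ be linearly independent, and take $r$ so large that they remain independent on $\Omega_r$. For $\ell=\ell_i$, $\phi\in\Omega_r$ and $\operatorname{Re}s\ge0$, define
\[
\ell^s(\phi,v)=\sum_{b(\Delta)\le t}(-1)^{\dim\Delta}e^{(s-1)b(\Delta)}\ell(E_\Delta\phi,v)\qquad(t\gg0).
\]
By \eqref{eq:conv}, the sum is continuous for $\operatorname{Re}s\ge0$ and holomorphic for $\operatorname{Re}s>0$. To see that it does not depend on $t$, consider the complex measure on $\R$ to which each cell $\Delta$ contributes the mass $(-1)^{\dim\Delta}\ell(E_\Delta\phi,v)$ at the point $b(\Delta)$. By Lemma \ref{lem:expand}, it gives $(-\infty,t]$ the mass $\ell(\phi,v)$ for all large $t$. Hence it vanishes on a neighborhood of $+\infty$. This proves the independence of $t$, and also that $\ell^1=\ell$. Replacing $\Delta$ by $p\Delta$ shows that $\ell^s\in\Per(\Omega_r,\nu^s)$.

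Some determinant $\det(\ell_i^s(\phi_j,v_j))$ is nonzero at $s=1$. By the reflection principle it does not vanish on the whole imaginary axis. Fix an imaginary $s$ for which the $\ell^s_i$ are independent.

Choose representatives $\Delta_j$ for the $P(\rk)$-orbits of cells. For a unitary unramified character $\chi$, put $\chi(p\Delta_j)=\chi(p)$, which makes sense since stabilizers are compact. For all $\phi\in\Omega$, define
\[
\ell_i^{s,\chi}(\phi,v)=\sum_\Delta(-1)^{\dim\Delta}\chi(\Delta)^{-1}\ell_i^s(E_\Delta\phi,v).
\]
This converges absolutely, by \eqref{eq:conv} in the case $\nu=1$, $b=0$. It lies in $\Per(\Omega,\nu^s\chi)$ and is continuous in $\chi$. For $\chi=1$ it extends $\ell_i^s$, by Lemma \ref{lem:expand}. Hence $\dim\Per(\Omega,\nu^s\chi)\ge m$ for all unitary $\chi$ near $1$. By generic irreducibility \cite[Th\'eor\`eme VI.8.5]{Re}, the tempered representation $\Ind(\tau\otimes\nu^s\chi)$ is irreducible for some such $\chi$. Since irreducible tempered representations are themselves standard modules, part (1) follows. \qed

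\medskip

\noindent\textbf{Proof of part (2).}
Embed $G$ in $\mathbf G\times\mathbf G$ by $g\mapsto(g,c(g))$, and apply the constructions above to the admissible representation $\Omega\otimes\Omega$. Its matrix coefficients are integrable on $G(\rk)$. Let $\sw$ exchange the two tensor factors, and put
\[
I(\Phi,\Phi')=\int_{G(\rk)}\la\Phi,g\Phi'\ra\od g.
\]
The substitution $g\mapsto c(g)$ and the hypothesis give $I(\sw\Phi,\Phi')=I(\Phi,\sw\Phi')=I(\Phi,\Phi')$.

Let $\beta$ be any $G(\rk)$-invariant functional on $\Omega\otimes\Omega$. Let $\Delta_j$ represent the $G(\rk)$-orbits of cells, with stabilizers $G_j$. As $E_{\Delta_j}$ has finite rank, $\beta\circ E_{\Delta_j}=\la\cdot,\Phi_j\ra$ for some vector $\Phi_j$. Then $\beta(E_{g\Delta_j}\Phi)=\la\Phi,g\Phi_j\ra$. So Lemma \ref{lem:expand} applies with $b=0$, and gives
\[
\beta(\Phi)=\sum_j\frac{(-1)^{\dim\Delta_j}}{\operatorname{vol}(G_j)}\,I(\Phi,\Phi_j)\qquad(\Phi\in(\Omega\otimes\Omega)_r).
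\]
Since $r$ is arbitrary, $\beta\circ\sw=\beta$.

We finish by the argument of Gelfand and Kazhdan. Let $\pi$ be irreducible and tempered, and let $T_1,T_2:\Omega\to\pi^\vee$ be nonzero $G(\rk)$-maps. The bilinear form $(\phi,\phi')\mapsto\la T_1\phi,T_2J\phi'\ra$ is invariant, hence symmetric. Comparing its left and right kernels gives $\ker T_1=\ker(T_2J)$. The same holds with $T_2$ in place of $T_1$. Thus $\ker T_1=\ker T_2$, and the two maps are proportional by Schur's lemma. Part (1) extends the bound to all standard modules. \qed

\section{Proof of Theorem \ref{thm:main}}

Fix a free polarized datum. Let $\mathbf d$ span $\bigwedge^{\mathrm{top}}\mathfrak u\subset\bigwedge^\bullet\g$, and let $D$ be the character by which $Q$ acts on $\mathbf d$. Each $\g_i$ is a self-dual representation of the connected group $H_0$, so $D|_H=1$ and $H(\rk)$ is unimodular. Hence the compactly induced representation
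\[
\Omega=\operatorname{ind}_{H(\rk)}^{G(\rk)}\omega
\]
has an invariant inner product, and $\mathrm B_H(\pi\times\omega,\C)=\mathrm B_G(\pi\times\Omega,\C)$. The implication (a)$\Rightarrow$(b) thus reduces to the following statement.

\begin{prp}\label{prp:key}
If condition \textup{(a)} holds, then $\Omega$ satisfies the hypotheses of Theorem \ref{thm:crit}\textup{(2)} for suitable $\mathbf G$, $c$ and $J$.
\end{prp}

We will translate (a) into a statement on Borel orbits, construct $\mathbf G$, prove \eqref{eq:int}, construct $c$, and finally prove that \eqref{eq:sym} is symmetric. Geometric statements refer to $\bar\rk$ unless a field is named.

Let $B=TN$ be a Borel subgroup of $G$. Since $X$ is spherical, it has finitely many $B$-orbits. The stabilizer $G_x$ of a point $x$ acts on the fiber $\Psi_x$ through a homomorphism $\psi_x:G_x\to\Ga$. Call the orbit $Bx$ \emph{critical} if the identity component of $B_x$ is unipotent and $\psi_x$ vanishes on it. The open orbit is critical.

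Let $x$ lie in the open orbit. For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding parabolic subgroup of semisimple rank one, and put $C_\alpha=G_x\cap P_\alpha$. This one-dimensional group has a free orbit in $P_\alpha/B\cong\mathbb P^1$. That orbit is open, hence connected, so $C_\alpha$ is $\Gm$ or $\Ga$.

\begin{lem}\label{lem:orbits}
The following are equivalent.
\begin{enumerate}
\item[(i)] The generic fibers of $\mu$ are connected.
\item[(ii)] The open $B$-orbit is the only critical one.
\item[(iii)] For each simple root $\alpha$, either $C_\alpha\cong\Gm$, or $\psi_x|_{C_\alpha}\ne0$.
\item[(iv)] The generic fibers of $\cM\to\g^*\git G$ are single $G$-orbits with trivial stabilizers.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in\mathfrak t^*$, put $\cM_\lambda=\{m:\mu(m)|_{\fb}=\lambda\}$. Its part over an orbit $Bx'$ is empty unless $\lambda=\mathrm d\psi_{x'}$ on $\fb_{x'}$. In that case it is a torsor under the conormal bundle of the orbit, so it is irreducible of dimension $\dim X$. The part over the open orbit is a free orbit $Bm_\lambda$, with $m_\lambda$ over $x$. For generic $\lambda$, exactly the critical orbits contribute, and $\cM_\lambda\cong N\times\mu^{-1}(\lambda)$ is smooth. This proves (i)$\Leftrightarrow$(ii). For generic $\lambda$ the stabilizer of $\mu(m_\lambda)$ lies in $B$, so the orbit $Gm_\lambda$ is free. This gives (ii)$\Rightarrow$(iv), and (iv)$\Rightarrow$(i) is clear.

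The non-open $B$-orbits in $P_\alpha x$ are the orbits $Bp^{-1}x$, where $pB$ is a fixed point of $C_\alpha$ on $P_\alpha/B$. The stabilizer of $p^{-1}x$ in $B$ is $p^{-1}C_\alpha p$. So (iii) says that none of these orbits is critical, and (ii)$\Rightarrow$(iii).

Assume (iii), and let $\lambda$ be generic. The orbit $P_\alpha m_\lambda$ meets $\cM_{s_\alpha\lambda}$, necessarily over the open $B$-orbit. Hence $Gm_\lambda$ depends only on the Weyl group orbit of $\lambda$. The union of the orbits $Gm_\lambda$ has dimension $\dim G+\rank G=\dim\cM$, so it is dense in $\cM$. Thus a generic fiber of $\cM\to\g^*\git G$ has a dense $G$-orbit, and $\mu^{-1}(\lambda)$ has a dense $T$-orbit. This proves (i).
\end{proof}

Let $Y=L\times^{H_0}V$ be the fiber of $X\to G/Q$ over the base point. It is the variety attached to the polarized datum for $L$ given by the zero triple, $H_0$ and $W$. Let $U^-$ be opposite to $U$. Then $U^-\times Y\to X$ is an open immersion, and $\Psi|_Y$ is $L$-equivariantly trivial. Taking $B=B_LU^-$ with $B_L$ a Borel subgroup of $L$, we see that $X$ is free if and only if $Y$ is, and that (iii) for $X$ implies (iii) for $Y$.

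\begin{rem}\label{rem:free}
The proof above shows that for a free datum, $G$ acts generically freely on $\cM$ and $\dim\cM=\dim G+\rank G$. Conversely, assume these two properties. If $e=0$, the datum is free by Knop's description of the generic stabilizer of a cotangent bundle \cite[Section 8]{Kn1}. In general, identify $T^*Y$ with the points of $\cM$ over $Y$ whose moment vanishes on $\mathfrak u^-$. Translating by multiples of $\mathrm d\log D$ shows that the $L$-moment of a generic such point acts invertibly on $\g/\fl$. Hence $G\times^LT^*Y\to\cM$ is generically finite, and dominant by dimension. So $L$ acts generically freely on $T^*Y$, and Knop's theorem applies to $Y$.
\end{rem}

\begin{lem}\label{lem:adm}
There is a unipotent $\rk$-group $\mathbf N$ with an action of $G$ such that $\Omega$ extends to an admissible representation of $(G\ltimes\mathbf N)(\rk)$ preserving the inner product.
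\end{lem}

\begin{proof}
Recall that a subgroup is observable if each of its algebraic representations embeds in a representation of the ambient group. Stabilizers of vectors and subgroups with affine quotient are observable \cite{Gr}. The stabilizer of $\mathbf d$ is $Q^1=L^1U$, where $L^1=\ker D|_L$, and $Q^1/H=L^1/H_0$ is affine. So $Q^1$ and $H$ are observable in $G$. We may therefore choose
\begin{itemize}
\item a $G$-module $R_1$ and an $H$-fixed vector $v_H\in R_1$, having $\mathbf d$ as a component, such that the orbit map $Q^1/H\to R_1$ is a closed immersion;
\item a $G$-module $R_2$ and an $H$-equivariant surjection $R_2\to\operatorname{Lie}\Heis(W)$.
\end{itemize}
Let $\mathbf N$ be the product of $R_1^*$ and the free two-step nilpotent group on $R_2$. Mapping $R_1^*$ to the center by evaluation at $v_H$, we obtain an $H$-equivariant surjection $\mathbf N\to\Heis(W)$. Thus $\omega$ extends to $(H\ltimes\mathbf N)(\rk)$, and $\Omega$ is the representation of $(G\ltimes\mathbf N)(\rk)$ compactly induced from it.

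Let $\phi\in\Omega$ be fixed by a given compact open subgroup. Write $G(\rk)=KL(\rk)U(\rk)$ with $K$ compact, and suppose that $\phi(kl)\ne0$. Invariance under a lattice in $R_1^*$ bounds $lv_H$, and in particular bounds $|D(l)|$ from above. Invariance under a neighborhood of $1$ in $\exp\g_2$ bounds $\Ad(l)f$. Since
\[
\prod_{i>0}\det\big(\operatorname{ad}(\Ad(l)f)^i:\g_i\to\g_{-i}\big)
\]
is a fixed nonzero multiple of $D(l)^{-2}$, this bounds $|D(l)|$ from below. Hence $l$ is bounded modulo $L^1(\rk)$, and then modulo $H_0(\rk)$ by the choice of $v_H$.

So $\phi$ is determined by its values at finitely many points that do not depend on $\phi$. Each of these values is fixed by a given open subgroup of $\Heis(W)(\rk)$, and so lies in a fixed finite-dimensional space.
\end{proof}

Next we prove a convergence result. Let $\Gamma$ be a connected reductive group. Say that a smooth irreducible $\Gamma$-variety $Z$ is \emph{of type $T$} if a Borel subgroup has a dense orbit $Bz$ with finite stabilizer, and the identity component of the one-dimensional group $\Gamma_z\cap P_\alpha$ is a torus for every simple root $\alpha$. Let $\mathcal S(Z(\rk))$ be the space of locally constant, compactly supported half-densities on $Z(\rk)$, with its natural inner product.

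\begin{lem}\label{lem:conv}
Let $\Gamma$ and $Z$ be defined over $\rk$, with $Z$ of type $T$. Then
\[
\int_{\Gamma(\rk)}\la|\phi|,g|\phi'|\ra\,\Xi^\Gamma(g)\od g<\infty\qquad(\phi,\phi'\in\mathcal S(Z(\rk))).
\]
\end{lem}

\begin{proof}
We prove this first over every sufficiently large finite extension $\rk'$, and then descend.

\emph{Step 1: a locally integrable half-density.} Let $\mathbf s(g,z)\in\bigwedge^{\mathrm{top}}T_zZ$ be the wedge product of the vector fields of $\Ad(g)\xi$, where $\xi$ runs over a basis of $\fb$. Then $\mathbf s$ is a section of a line bundle on $\Gamma/B\times Z$. By an $\alpha$-line we mean a fiber of $\Gamma/B\times Z\to\Gamma/P_\alpha\times Z$. The bundle has degree two on such a line. On a generic $\alpha$-line, $\mathbf s$ has two distinct zeros, namely the fixed points of the torus in the definition of type $T$. We claim that
\begin{equation}\label{eq:klt}
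\int_{Z(\rk')}|\phi|\,|\mathbf s(1,\cdot)|^{-1/2}<\infty\qquad(\phi\in\mathcal S(Z(\rk'))).
\end{equation}

Choose a proper birational equivariant morphism $\tilde Z\to Z$ with $\tilde Z$ smooth and toroidal, and define $\mathbf s$ on $\Gamma/B\times\tilde Z$ in the same way. Take $\rk'$ such that $\Gamma$ splits and $\tilde Z$ and its $B$-stable prime divisors are defined over $\rk'$. By the local structure theorem \cite[Theorem 29.1]{Ti}, the complement of the colors in $\tilde Z$ meets every $\Gamma$-orbit, and is the product of the unipotent radical of $B$ with a smooth toric variety. On this open set the divisor of $\mathbf s(1,\cdot)$ is the toric boundary, which is reduced with normal crossings.

Call a point of $(\Gamma/B\times\tilde Z)(\rk')$ \emph{good} if $|\mathbf s|^{-(1+\varepsilon)/2}$ is integrable near it for some $\varepsilon>0$. By the last paragraph, there is a good point above each $z\in\tilde Z(\rk')$. We show that if one point of an $\alpha$-line is good, then all are.

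Near the line, $\mathbf s$ is a family of binary quadratic forms $\mathbf s_y$, with $y$ in an open subset of $(\Gamma/P_\alpha\times\tilde Z)(\rk')$. Since $|\mathbf s|\ll\|\mathbf s_y\|$, the existence of a good point shows that $\|\mathbf s_y\|^{-(1+\varepsilon)/2}$ is locally integrable for some $\varepsilon>0$. For $0<\varepsilon'<1$ we have
\[
\int_{\mathbb P^1(\rk')}|\mathbf s_y|^{-(1+\varepsilon')/2}\ll\|\mathbf s_y\|^{-(1-\varepsilon')/2}\,|\operatorname{disc}\mathbf s_y|^{-\varepsilon'/2}.
\]
Indeed, by homogeneity we may assume $\|\mathbf s_y\|=1$. Then $|\mathbf s_y|\ge\varrho\max(\varrho,|\operatorname{disc}\mathbf s_y|^{1/2})$, where $\varrho$ is the distance to the nearer root, and integration gives the bound. The discriminant is a nonzero regular function, so its small negative powers are locally integrable. By H\"older's inequality the right side is locally integrable for small $\varepsilon'$. So the whole line is good.

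Any two points of $(\Gamma/B)(\rk')$ are joined by a chain of such lines, so every point is good. The pullback of $\phi$ to $\tilde Z(\rk')$ is bounded and compactly supported. We may assume that $\phi\ge0$ is invariant under a special maximal compact subgroup $K$, which acts transitively on $(\Gamma/B)(\rk')$. Fubini's theorem now gives \eqref{eq:klt}.

\emph{Step 2: convergence over $\rk'$.} For $\phi$ as just chosen, the Iwasawa decomposition gives
\[
\int_{\Gamma(\rk')}\la\phi,g\phi\ra\,\Xi^\Gamma(g)\od g=\int_{B(\rk')}\la\phi,b\phi\ra\,\delta_B(b)^{1/2}\od_lb.
\]
Pull $\phi$ back to $B(\rk')$ along one of the finitely many open orbits, and write it as $F(b)(\mathrm d_lb)^{1/2}$. Up to a constant, the contribution of this orbit is
\[
\iint F(b')F(b^{-1}b')\,\delta_B(b)^{1/2}\od_lb'\od_lb=\Big(\int F\,\delta_B^{1/2}\od_lb\Big)^2 .
\]
The right Haar measure $\delta_B\,\mathrm d_lb$ is the pullback of $|\mathbf s(1,\cdot)|^{-1}$. So this is finite by \eqref{eq:klt}.

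\emph{Step 3: descent.} Consider the map $\Gamma\times Z\to Z\times Z$, $(g,z)\mapsto(z,g^{-1}z)$. By resolution of singularities, $\Gamma\times Z$ is the complement of a strict normal crossing divisor in a smooth $\rk$-variety that is proper over $Z\times Z$, and on which $g\mapsto[\bigwedge^\bullet\Ad(g)]$ extends to a morphism to projective space. Over any finite extension of $\rk$, the density $\phi\cdot(g\phi)\,\|g\|^{-1/2}\mathrm dg$ has compact support on this variety. Near a point of its support it is comparable to $\prod|x_i|^{a_i}\,\mathrm dx$, where the $x_i$ are local equations of the boundary components. The exponent $a_i$ depends only on the component, and not on the field.

Take $\rk'$ so large that each boundary component has a $\rk'$-point lying on no other. Step 2 and \eqref{eq:Xi} show that all $a_i>-1$. Hence the density is integrable over $\rk$, and remains so after multiplication by a small positive power of $\|g\|$. The lemma follows from \eqref{eq:Xi}.
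\end{proof}

From here until the end of the proof of Proposition \ref{prp:key}, assume (a). Then Lemma \ref{lem:orbits}(i)--(iv) hold for both $X$ and $Y$. In particular the $L$-variety $Y$ is of type $T$. The $G$-variety $X$ need not be, and for this reason we pass to $\Psi$.

Let $a\in\Gm$ act on $\Heis(W)$ by $a$ on $W$ and by $a^2$ on the center. Let $a\mapsto a^h$ be the cocharacter defined by $h$. Then $a\cdot[g,n]=[ga^{-h},a\cdot n]$ is an action of $\Gm$ on $\Psi$. It commutes with $G$, descends to $X$, and rescales the $\Ga$-action by $a^2$.

\begin{lem}\label{lem:lift}
The $G\times\Gm$-variety $\Psi$ is of type $T$. Let $A\subset\rk^\times$ be a compact open subgroup not containing $-1$, and view elements of $\Omega$ as half-densities on $\Psi(\rk)$. For a suitable Haar measure on $A$, the map
\[
\phi\mapsto\tilde\phi=\int_Aa\cdot\phi\od a
\]
is a $G(\rk)$-equivariant isometry of $\Omega$ into $\mathcal S(\Psi(\rk))$.
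\end{lem}

\begin{proof}
Let $x$ lie in the open $B$-orbit of $X$. Its stabilizer $T_x$ in $B\times\Gm$ projects isomorphically onto $\Gm$, and acts on the affine line $\Psi_x$ with linear part $a^2$. So a generic $z\in\Psi_x$ has a dense $B\times \Gm$-orbit and a finite stabilizer. The stabilizer of $x$ in $P_\alpha\times\Gm$ is $C_\alpha\rtimes T_x$. If $C_\alpha\cong\Gm$, it fixes $z$. Otherwise it acts simply transitively on $\Psi_x$, by (iii), and the stabilizer of $z$ is isomorphic to $T_x$. This proves the first assertion.

Along the fibers of $\Psi\to X$, the half-density $a\cdot\phi$ transforms by the character $t\mapsto\psi(a^{-2}t)$. For $a$ in a small open subgroup $A'\subset A$, it has the same support as $\phi$ in $X(\rk)$, and agrees with $\phi$ on a compact subset of $\Psi(\rk)$ that maps onto this support. So $\int_{A'}a\cdot\phi\od a$ has compact support, and so does $\tilde\phi$, which is a finite sum of its translates. As $a\mapsto a^{-2}$ is injective on $A$, the Plancherel formula on the fibers shows that $\|\tilde\phi\|^2$ is a constant multiple of $\int_A\|a\cdot\phi\|^2\od a$, hence of $\|\phi\|^2$.
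\end{proof}

We turn to the involution. The point is to find it over $\rk$, and this rests on a rigidity property.

\begin{lem}\label{lem:rigid}
Let $z\in L$ and $\rho\in\GL(V)$ commute with $H_0$. Then there is $\eta\in H_0$ that acts on $V$ as $\rho$ and is such that $z^{-1}\eta$ is central in $L$.
\end{lem}

\begin{proof}
We must show that the $L$-automorphism $\vartheta[l,v]=[lz^{-1},\rho v]$ of $Y$ is the action of a central element of $L$.

First, $\vartheta$ preserves each $B_L$-stable prime divisor. To see this, take a central isogeny $\tilde L\to L$ with $\tilde L$ factorial. Let $\tilde B_L$ and $\tilde H_0$ be the identity components of the inverse images of $B_L$ and $H_0$. The divisor pulls back to the zero set of a $\tilde B_L\times\tilde H_0$-eigenfunction $F$ on $\tilde L\times V$. A lift $\tilde z$ of $z$ centralizes the connected group $\tilde H_0$, so $F(l\tilde z^{-1},\rho v)$ has the same eigencharacter as $F$. Since $\tilde B_L\times\tilde H_0$ has a dense orbit, the two functions are proportional.

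Let $y$ lie in the open $B_L$-orbit, and write $\vartheta y=by$ with $b\in B_L$. Let $\alpha$ be a simple root of $L$, with parabolic subgroup $P_\alpha\subset L$. Then $\vartheta(py)=pby$ for $p\in P_\alpha$. Right multiplication by $b$ on $B_L\backslash P_\alpha\cong\mathbb P^1$ fixes the base point. It also fixes the two fixed points of $C_\alpha$, since they correspond to two distinct $B_L$-orbits of codimension one. So it is trivial, and $\alpha(b)=1$.

Finally, the lift of $\vartheta$ to $T^*Y$ preserves the moment map, and $\vartheta m_\lambda=bm_\lambda$, with $m_\lambda$ as in the proof of Lemma \ref{lem:orbits}. So $b$ fixes the regular semisimple element $\mu(m_\lambda)$ for generic $\lambda$. Thus $b$ is a semisimple element of $B_L$ killed by all simple roots, and is central.
\end{proof}

A \emph{Weyl involution} of a connected reductive group is an automorphism that inverts a maximal torus. All Weyl involutions have the same image in the outer automorphism group. We say that an automorphism with this image is \emph{of Weyl type}. Put $w=\exp(e)\exp(-f)\exp(e)$.

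\begin{lem}\label{lem:inv}
There are an automorphism $c$ of $G$ and an anti-symplectic map $\gamma\in\GL(W)$, both defined over $\rk$ and of square one, such that
\begin{equation}\label{eq:Sigma}
\begin{gathered}
c(e,h,f)=(-e,h,-f),\qquad c(H_0)=H_0,\\
\gamma\eta=c(\eta)\gamma\quad(\eta\in H_0),\qquad\gamma|_{\g_1}=c|_{\g_1},
\end{gathered}
\end{equation}
and $\gamma$ exchanges $V$ and $V^*$. Moreover $\theta=\Ad(w)\circ c$ restricts to an involution of $L$ of Weyl type, and $T^*Y$ has an involution $\sigma$ with
\begin{equation}\label{eq:sigma}
\sigma(lm)=\theta(l)\sigma(m),\qquad\mu(\sigma m)=-\theta\mu(m)\qquad(l\in L,\ m\in T^*Y).
\end{equation}
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of pairs $(c,\gamma)$ over $\bar\rk$ that satisfy \eqref{eq:Sigma}, with $\gamma$ anti-symplectic and with $c$ and $c|_{H_0}$ of Weyl type. It is Galois stable and stable under inversion, and $H_0$ acts on it by $\eta(c,\gamma)=(\Ad(\eta)c,\eta\gamma)$. For any member, $c(w)=w^{-1}$, so $\theta^2=c^2$.

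\emph{The set $\Sigma$ is not empty.} The variety $L/H_0$ is spherical, being an image of $Y$. By a theorem of Akhiezer and Vinberg (\cite{AV}; see \cite[Proposition 2]{AP}), some Weyl involution $\theta$ of $L$ preserves $H_0$ and restricts to a Weyl involution of $H_0$. Two Weyl involutions inverting the same maximal torus differ by conjugation by an element of that torus, so $\theta$ extends to a Weyl involution of $G$. Now $(\theta f,h,\theta e)$ and $(e,h,f)$ are $\mathfrak{sl}_2$-triples in the centralizer of $H_0$ with the same semisimple element. By Malcev's theorem they are conjugate under the centralizer of $H_0$ in $L$. After composing $\theta$ with such a conjugation, we have $\theta(e,h,f)=(f,-h,e)$. Put $c=\Ad(w)^{-1}\theta$. The twist of $S$ by $c|_{H_0}$ is isomorphic to $S^*\cong S$, and over $\bar\rk$ all invariant symplectic forms on $S$ are equivalent. This provides $\gamma$ on $S$. On $\g_1$ we take $\gamma=c$.

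\emph{The action on $\Sigma$ is transitive.} By Lemma \ref{lem:rigid} with $z=1$, each scalar on $V$ is the action of a central element of $H_0$. Hence $V$ and $V^*$ have no common constituent. Since $c$ inverts the center of $H_0$, it also follows that $\gamma$ exchanges $V$ and $V^*$ for each $(c,\gamma)\in\Sigma$. Up to the action of $H_0$, two members of $\Sigma$ differ by a pair $(\Ad(z),\rho)$, where $z$ centralizes $H_0$ and the triple, and $\rho\in\mathrm{Sp}(W)$ commutes with $H_0$ and equals $\Ad(z)$ on $\g_1$. Then $\rho$ preserves $V$ and $V^*$. Take $\eta$ as in Lemma \ref{lem:rigid}; it acts on $W$ as $\rho$. The element $z^{-1}\eta$ acts trivially on $\g_0$, $\g_1$ and $e$. These generate $\g_{\ge0}$, so $z^{-1}\eta$ is central in $G$. This proves transitivity. In particular $\theta|_L$ is of Weyl type for every member of $\Sigma$.

\emph{A rational member.} We have $T^*Y=L\times^{H_0}\mathcal F$, where
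\[
\mathcal F=\{(\xi,x)\in\fl^*\times W:\ \xi|_{\mathfrak h_0}=\mu_W(x)\}\cong\mathfrak h_0^\perp\times W
\]
and $\mu_W$ is the moment map of $W=T^*V$. A member of $\Sigma$ acts on $\mathcal F$ by $(\xi,x)\mapsto(-\theta\xi,\gamma x)$, and this extends to an automorphism $\sigma$ of $T^*Y$ satisfying \eqref{eq:sigma}. As $-\theta$ is trivial on $\fl^*\git L$, Lemma \ref{lem:orbits}(iv) shows that $\Sigma$ preserves the $H_0$-orbit of a generic point $p\in\mathcal F(\rk)$, and that this orbit is free. So exactly one member $(c,\gamma)$ of $\Sigma$ fixes $p$. By uniqueness it is defined over $\rk$. Its square is induced by an element of $H_0$ fixing $p$, and so is trivial.
\end{proof}

The next lemma is all that we need to know about orbits on the product.

\begin{lem}\label{lem:generic}
For every $\rk$-point $(y_1,y_2)$ of some dense Zariski open subset of $Y\times Y$, there is $l\in L(\rk)$ with $ly_1=y_2$ and $\theta(l)l=1$.
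\end{lem}

\begin{proof}
Put $n=\dim Y$, so that $\dim L=2n-\rank L$, and let
\[
\cN=\{(m_1,m_2)\in T^*Y\times T^*Y:\ \mu(m_1)=\mu(\sigma m_2)\}.
\]
Each component of $\cN$ has dimension at least $4n-\dim L=2n+\rank L$.

We claim that the fibers of $\cN\to\fl^*\git L$ have dimension at most $2n$. Let $O=L\xi$ be a coadjoint orbit. By the dimension formula for Springer fibers \cite{St}, there is $\lambda$ such that $\{\xi'\in O:\xi'|_{\fb_L}=\lambda\}$ has dimension $\frac12\dim O$. Its inverse image in $T^*Y$ has dimension at most $n$, by the first lines of the proof of Lemma \ref{lem:orbits}. Hence $2\dim\mu^{-1}(\xi)+\dim O\le2n$. This proves the claim, as only finitely many orbits lie over each point of $\fl^*\git L$.

So every component of $\cN$ dominates $\fl^*\git L$. Let $\cN^\circ\subset\cN$ be the dense open subset lying over an open set of regular semisimple classes where Lemma \ref{lem:orbits}(iv) holds. By \eqref{eq:sigma}, $\cN$ is defined by $\mu(m_1)+\theta\mu(m_2)=0$, so its fibers over $Y\times Y$ are vector spaces. Therefore a generic $\rk$-point $(y_1,y_2)$ lifts to a $\rk$-point $(m_1,m_2)$ of $\cN^\circ$.

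By (iv), $m_2=lm_1$ for a unique $l$, which is therefore in $L(\rk)$. Likewise $\sigma m_2=tm_1$, where $t$ lies in the maximal torus centralizing $\xi=\mu(m_1)$. The automorphism $\Ad(l)^{-1}\theta$ is of Weyl type and sends the regular element $\xi$ to $-\xi$. So it inverts this torus, and $\theta(t)=lt^{-1}l^{-1}$. From $lm_1=\sigma(tm_1)=\theta(t)\sigma m_1$ we get
\[
\sigma m_1=ltm_1=l\sigma m_2=\sigma(\theta(l)lm_1).
\]
Since $m_1$ has trivial stabilizer, $\theta(l)l=1$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prp:key}.}
Take $\mathbf G=G\ltimes\mathbf N$ from Lemma \ref{lem:adm}. Condition \eqref{eq:int} follows from Lemmas \ref{lem:conv} and \ref{lem:lift}, on restricting the integral over $(G\times\Gm)(\rk)$ to the product of $G(\rk)$ with a small open subgroup.

Take $(c,\gamma)$ from Lemma \ref{lem:inv}. The map $U\to\Heis(W)$ intertwines $c$ with the automorphism $(x,t)\mapsto(\gamma x,-t)$. So the Fourier transform from $V$ to $V^*$, combined with $\gamma$ and complex conjugation, gives a conjugate-linear bijection $J_\omega$ of $\omega$ with $J_\omega\omega(\eta)=\omega(c(\eta))J_\omega$ for $\eta\in H(\rk)$. Put $(J\phi)(g)=J_\omega(\phi(c(g)))$.

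It remains to prove the symmetry of \eqref{eq:sym}. Let $G$ act on $X\times X$ and on $\Omega\otimes\Omega$ through $g\mapsto(g,c(g))$. In the notation of Section 2, we must show that $I(\Phi,\Phi')=I(\Phi,\sw\Phi')$.

\emph{Restriction to an open set.} The function
\[
\Theta([g_1,v_1],[g_2,v_2])=\kappa(g_1\mathbf d,c(g_2)\mathbf d)
\]
on $X\times X$ is $G$-invariant; here $\kappa$ is extended to $\bigwedge^\bullet\g$. It is nonzero exactly above the open $G$-orbit in $G/Q\times G/Q$. Hence the map $(g,y_1,y_2)\mapsto g\cdot(y_1,w^{-1}y_2)$ gives
\begin{equation}\label{eq:cell}
G\times^L(Y\times Y)\cong\{\Theta\ne0\},
\end{equation}
where $L$ acts on $Y\times Y$ through $l\mapsto(l,\theta(l))$.

Let $1_n$ be the characteristic function of $\{|\Theta|\ge q^{-n}\}$. It is invariant under $A\times A$, so it commutes with the tensor square of the isometry in Lemma \ref{lem:lift}. Thus
\[
|\la1_n\Phi,g\Phi'\ra|=|\la1_n\tilde\Phi,g\tilde\Phi'\ra|\le\la|\tilde\Phi|,g|\tilde\Phi'|\ra .
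\]
For pure tensors, the right side is a product of two square-integrable functions of $g$, by Lemma \ref{lem:conv} and the observation after \eqref{eq:Xi}. By dominated convergence, $I(1_n\Phi,\Phi')\to I(\Phi,\Phi')$, and likewise with $\sw\Phi'$ in place of $\Phi'$. As $1_n$ commutes with $G(\rk)$ and with $\sw$, we may assume that $\Phi$ and $\Phi'$ have compact support in the open set \eqref{eq:cell}.

Unfolding \eqref{eq:cell} then bounds $\int_{G(\rk)}\la|\Phi|,g|\Phi'|\ra\od g$ by an integral of the same form for $L(\rk)$ acting on $Y\times Y$. The latter is finite, by Lemma \ref{lem:conv} for $Y$. So Fubini's theorem gives
\[
I(\Phi,\Phi')=\int_{(X\times X)(\rk)}\Phi\cdot\overline{O(\Phi')},\qquad O(\Phi')(x)=\int_{G(\rk)}(g\Phi')(x)\od g .
\]
It suffices to show that $O(\sw\Phi')=O(\Phi')$ almost everywhere.

\emph{Generic orbits.} Elements of $\Omega$ are sections of a line bundle $\mathcal L$ on the open and closed subset $G(\rk)\times^{H(\rk)}V(\rk)$ of $X(\rk)$. Since $\omega(H_0(\rk))$ preserves positive functions, the fibers of $\mathcal L$ over $Y_0=L(\rk)\times^{H_0(\rk)}V(\rk)$ contain positive half-lines that are permuted by $L(\rk)$.

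By \eqref{eq:cell}, we need only consider points $x=(y_1,w^{-1}y_2)$ with $(y_1,y_2)\in Y_0\times Y_0$ generic. Take $l$ from Lemma \ref{lem:generic}, and consider the transformation $j=l^{-1}w\circ\sw$ of $\mathcal L\boxtimes\mathcal L$. Since $c(w)=w^{-1}$, we have $j^2=(\theta(l)l)^{-1}=1$, and for $u_i\in\mathcal L_{y_i}$,
\[
j(u_1\otimes w^{-1}u_2)=l^{-1}u_2\otimes w^{-1}lu_1 .
\]
So $j$ fixes $x$ and acts on the fiber at $x$ by a positive scalar of square one, that is, trivially. Conjugation by $j$ preserves $G(\rk)$ and its Haar measure. Therefore $O(\sw\Phi')(x)=O(j\Phi')(x)=O(\Phi')(x)$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Condition (a) is geometric, so Proposition \ref{prp:key} and Theorem \ref{thm:crit} apply over every finite extension of $\rk$. This gives (a)$\Rightarrow$(b). The Langlands classification gives (b)$\Rightarrow$(c).

Suppose that (a) fails. By Lemma \ref{lem:orbits} there are at least two critical orbits. After a finite extension of $\rk$, we may assume that $G$ is split, that $B$ is defined over $\rk$, and that both orbits meet $G(\rk)\times^{H(\rk)}V(\rk)$. Let $B^1\subset B(\rk)$ be the union of its compact subgroups, and put $\Lambda=\C[B(\rk)/B^1]$.

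Taking $B^1$-coinvariants is exact. The finitely many $B(\rk)$-orbits thus give a finite filtration of $\Omega_{B^1}$ whose subquotients are cyclic $\Lambda$-modules. If $x$ lies in a critical orbit, then $B_x(\rk)$ is contained in $B^1$ and acts trivially on $\mathcal L_x$, so the corresponding subquotient is free. Hence $\Omega_{B^1}$ is a finitely generated $\Lambda$-module of rank at least two, and all its fibers have dimension at least two. By Frobenius reciprocity, $\dim\mathrm B_G(\pi\times\Omega,\C)\ge2$ for every unramified principal series $\pi$. Some of these are irreducible, so (c) fails. \qed

\section{Proof of Corollary \ref{cor:RS}}

We check the hypotheses of Theorem \ref{thm:main} after two reductions.

First, suppose that $\g_1=0$, as is the case in all five examples. Then condition (iii) of Lemma \ref{lem:orbits} for $Y$ implies the same condition for $X$. Indeed, let $\alpha$ be a simple root of $B=B_LU^-$ that is not a root of $L$. A root vector $e_{-\alpha}$ then lies in $\g_2$. Its root group fixes each point $[l,v]\in Y$, and translates the fiber of $\Psi$ there at the rate $\kappa(\Ad(l)f,e_{-\alpha})$. This is nonzero for generic $l$, because $\Ad(L)f$ is open in $\g_{-2}$.

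Second, the $B_L$-orbits on $Y$ correspond to the $H_0$-orbits on $L/B_L\times V$, with isomorphic stabilizers. So when $\g_1=0$, freeness and condition (a) depend only on the action of $H_0$ on $L/B_L\times V$. In particular they are unchanged if $G$ is replaced by $G\times H_0^{\mathrm{ab}}$, with $H_0$ embedded diagonally. In our examples $\chi$ factors through $H_0^{\mathrm{ab}}(\rk)$. Applying Theorem \ref{thm:main} to $\pi\boxtimes\chi$ therefore takes care of the twist.

In cases (1), (3), (4) and (5), the group $L$ has type $A_{n-1}\times A_{n-1}$, where $H_0=\GL_n$. The action in question is that of $\GL_n$ on triples consisting of two complete flags and a vector. It has a free open orbit, given by opposite flags and a vector with nonzero coordinates in an adapted basis. We may check (a) in case (1) alone. There the $G$-orbits on $\cM$ correspond to the $\GL_n$-orbits of triples $(Z,v,v^*)\in\mathfrak{gl}_n\times V\times V^*$, and the map to $\g^*\git G$ records the characteristic polynomials of $Z$ and $Z+vv^*$. These determine
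\[
p(t)=\det(t-Z),\qquad r(t)=v^*\operatorname{adj}(t-Z)\,v .
\]
If $p$ is separable and prime to $r$, then $Z$ is diagonalizable, and $r$ determines the nonzero products $v_iv_i^*$ in an eigenbasis. So $(p,r)$ determines a single free orbit, and Lemma \ref{lem:orbits}(iv) holds.

In case (2), the $G$-orbits on $\cM$ correspond to the $H_0$-orbits of quadruples $(Z_1,Z_2,v,v^*)$, with moment
\[
\begin{pmatrix}vv^*&Z_1\\ Z_2&0\end{pmatrix}.
\]
The characteristic polynomial of this matrix is $t^{m-n}\big(p(t^2)-t\,r(t^2)\big)$, where $p$ and $r$ are formed from $Z=Z_1Z_2$. Its even and odd parts determine $p$ and $r$, and so generically a single free orbit of triples $(Z,v,v^*)$. The factorizations of a matrix $Z$ of rank $m$ form one free $\GL_m$-orbit. Hence the generic fibers of $\cM\to\g^*\git G$ are single free orbits, and $\dim\cM=\dim G+\rank G$. The datum is free by Remark \ref{rem:free}, and it satisfies (a) by Lemma \ref{lem:orbits}. \qed

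\end{document}
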